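\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,a4wide}
\newcommand{\R}{{\mathbb R}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dis}{\operatorname{dis}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sign}{\operatorname{sign}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\pagestyle{plain}

\title{The Bartnik mass and the Dirac operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Bartnik mass of a compact three-manifold with nonnegative scalar curvature is determined, up to a constant factor, by an eigenvalue of a Dirac operator on the boundary. The boundary is assumed to have positive Gauss curvature and positive mean curvature. The factor only depends on upper and lower bounds for these two functions. The analogous statements for the Brown-York mass and the Hawking mass are false.
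\end{abstract}

\maketitle

\section{Introduction} \label{sect1}

A quasilocal mass should say how much a compact region contributes to the mass of an asymptotically flat space that contains it. Bartnik made this into a definition, by taking the infimum of the ADM masses of all admissible extensions of the region \cite{B89}. The drawback is that the infimum is rarely known, even in order of magnitude. A survey is \cite{McC}.

Other quasilocal masses can be computed by solving an equation on the region or on its boundary. Examples are the Brown-York mass \cite{BY} and Lott's spinorial energy \cite{Lott}, both of which have positivity theorems. It is a different question whether such a quantity measures the mass that an extension is forced to have. We will see that for the Brown-York mass, the answer is no.

We show that there is a spinorial mass for which the answer is yes. Lott compares spinors on the region with spinors from a background manifold, which is chosen in advance and has the same boundary metric. We instead let a Dirac operator on the boundary produce a Euclidean background. The two boundary metrics are then only conformal. Control of the conformal factor is what allows us to build an extension.

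We work in the Riemannian, or time-symmetric, setting. Let $N$ be a compact connected oriented Riemannian three-manifold with nonnegative scalar curvature. Let $\Sigma$ be a component of $\partial N$. Any other components are assumed to be minimal. Let $\gamma$, $K$ and $H$ be the metric, Gauss curvature and mean curvature of $\Sigma$, where the unit ball has $H=2$. We say that $N$ is {\em $\Lambda$-pinched} if
\[
\Lambda^{-1}\le K\le\Lambda, \qquad \Lambda^{-1}\le H\le\Lambda .
\]
Whenever $K$ and $H$ are positive, this holds for some $\Lambda$.

An {\em extension} of $N$ is a complete connected oriented asymptotically flat three-manifold $E$ with one end and integrable nonnegative scalar curvature, whose boundary is $(\Sigma,\gamma)$, has mean curvature $H$ in the direction of the end, and is outer-minimizing. Let $m(E)$ be its ADM mass. The Bartnik mass of $N$ is $m_B=\inf_E m(E)$.

Let $D$ be the Dirac operator of $(\Sigma,\gamma)$.

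\begin{definition}
Let $\lambda$ be the smallest positive number for which
\begin{equation} \label{eigen}
D\phi=\frac{\lambda}{2}H\phi
\end{equation}
has a nonzero solution. The spinorial mass of $N$ is
\[
\M=\frac{\lambda-1}{8\pi}\int_\Sigma H\,dA .
\]
\end{definition}

Equivalently, $\lambda/2$ is the first positive Dirac eigenvalue of the metric $H^2\gamma$. Hijazi and Montiel proved that $\lambda\ge1$ \cite{HM}, so $\M\ge0$. Our main result is the following.

\begin{theorem} \label{main}
Given $\Lambda$, there is some $C<\infty$ so that the following holds for all $\Lambda$-pinched $N$. \\
1. There is a scalar-flat extension $E$, foliated by spheres of positive mean curvature, with $m(E)\le C\M$. \\
2. Any extension $E$ has $m(E)\ge C^{-1}\M$. \\
In particular,
\[
C^{-1}\M\le m_B\le C\M .
\]
\end{theorem}

The constant does not depend on the topology of $N$, on its interior geometry, or on any derivatives of $K$ and $H$. The content of the theorem is in the case of small mass, and the main point is part 1.

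The standard bounds are $m_H\le m_B\le m_{BY}$ \cite{HI,ST}. Here
\[
m_H=\sqrt{\frac{\area(\Sigma)}{16\pi}}\left(1-\frac1{16\pi}\int_\Sigma H^2\,dA\right),\qquad
m_{BY}=\frac1{8\pi}\int_\Sigma(H_0-H)\,dA
\]
are the Hawking and Brown-York masses, and $H_0$ is the mean curvature of the isometric embedding of $\Sigma$ in $\R^3$. Neither one can replace $\M$ in Theorem \ref{main}.

\begin{proposition} \label{example}
For any $L<\infty$, there are scalar-flat metrics on the unit ball, arbitrarily $C^\infty$-close to the flat metric, with $m_H<0<m_B$ and $m_{BY}>L\,m_B$.
\end{proposition}

To describe the proof of Theorem \ref{main}, let $\phi$ solve (\ref{eigen}). We always normalize it so that $|\phi|^2$ has average value one. The spinorial Weierstrass representation turns $\phi$ into a map $X:\Sigma\to\R^3$ with induced metric $|\phi|^4\gamma$. This is the background surface. In Section \ref{sect3} we show that the mass controls its failure to be isometric.

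\begin{theorem} \label{factor}
Given $\Lambda$, there is some $C<\infty$ so that for all $\Lambda$-pinched $N$,
\[
\big\||\phi|^2-1\big\|^2_{W^{1/2,2}(\Sigma)}\le C\M .
\]
\end{theorem}

This is a quantitative form of the rigidity in the Hijazi-Montiel inequality. Both sides only involve $(\gamma,H)$, so it is also an obstruction to filling in boundary data with nonnegative scalar curvature. To prove it, we extend $X$ to a harmonic map $F$ into $\R^3$. A level set formula bounds the Hessian of $F$ in terms of $\M$. We then use the fact that along $\Sigma$, the middle singular value of $dF$ is exactly $|\phi|^2$, whatever the normal derivative of $F$ may be.

In Section \ref{sect4} we take the exterior of the background surface, correct the boundary metric by a conformal change, and correct the scalar curvature by a parabolic equation. The resulting cost in mass is controlled by the same norm that appears in Theorem \ref{factor}. Section \ref{sect2} has the elementary properties of $\M$, including its large sphere limit.

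The constants come from a compactness argument and are not explicit. We do not know whether the bounds on $H$ can be replaced by positivity. We do not treat higher dimensions or the Lorentzian case.

As for earlier work, the Bartnik mass is known for round spheres with constant mean curvature \cite{HI} and for stable minimal spheres \cite{MS}. Upper bounds that involve the roundness of $\gamma$ are in \cite{MP} and its references. For data near the unit sphere, Wiygul found the Bartnik mass to first order \cite{W18} and gave an upper bound to second order \cite{W21}. Our extension uses the parabolic method of Bartnik \cite{B93} and Shi-Tam \cite{ST}, with a different background. The level set formula is due to Stern \cite{Stern}; we use the versions of Bray-Kazaras-Khuri-Stern \cite{BKKS} and Alaee-Khuri-Yau \cite{AKY}. The idea of Lemma \ref{cut} comes from Dong and Song's work on stability of the positive mass theorem \cite{DS}. The proof of part 2 of Theorem \ref{main} combines that lemma with Herzlich's version \cite{Her} of Witten's argument \cite{Wit}.

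\section{The spinorial mass} \label{sect2}

Section \ref{sub2.1} fixes notation and recalls some facts about spinors. Section \ref{sub2.2} has the basic properties of $\M$. In Section \ref{sub2.3} we deduce Proposition \ref{example} from the two theorems.

\subsection{Background} \label{sub2.1}

All manifolds $N$ are $\Lambda$-pinched, for a fixed $\Lambda$. Put $\mu=\lambda-1$. By Gauss-Bonnet, $\int_\Sigma H\,dA$ is bounded above and below, so $\M$ is comparable to $\mu$.

Let $\sigma$ be the unit round metric on $S^2$, with area form $d\sigma$. We identify $\Sigma$ with $S^2$ so that $\gamma=e^{2f}\sigma$. Because $K$ is pinched, this can be done with
\begin{equation} \label{unif}
\|f\|_{W^{2,p}}\le C(\Lambda,p)
\end{equation}
for all $p<\infty$ \cite{CGY}. Sobolev norms on $\Sigma$ will refer to $\sigma$, and $\|\cdot\|_s$ will denote the $W^{s,2}$-norm. Multiplication by an element of $W^{1,4}$ is bounded on $W^{s,2}$ for $|s|\le1$. A statement involving an unspecified $p$ is meant for every $p\in(2,\infty)$.

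Choose a spin structure on $N$. Let $c$ be Clifford multiplication, let $D^N$ be the Dirac operator and let $\langle\cdot,\cdot\rangle$ be the real part of the inner product on spinors. Let $\nu$ be the outward unit normal. The integrated Lichnerowicz formula is
\begin{equation} \label{lich}
\int_N\left(|\nabla\psi|^2+\frac R4|\psi|^2-|D^N\psi|^2\right)=\int_{\partial N}\langle B\psi,\psi\rangle,\qquad B=D-\frac H2 .
\end{equation}
The eigenprojections $\pi_\pm$ of $\sqrt{-1}\,c(\nu)$ satisfy $D\pi_\pm=\pi_\mp D$. For any smooth spinor $\phi$ on $\partial N$, there is a unique smooth $\psi$ with $D^N\psi=0$ and $\pi_+\psi=\pi_+\phi$. For these facts, see \cite{HM}.

The spinor bundle is a quaternionic line bundle. The imaginary units $q_1,q_2,q_3$ act on the right, are parallel, and commute with Clifford multiplication. A spinor $\psi$ defines an $\R^3$-valued $1$-form $\omega_\psi$ by
\[
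\omega^a_\psi(Y)=\langle c(Y)\psi,\psi q_a\rangle .
\]
It satisfies $|\omega_\psi(Y)|=|\psi|^2|Y|$. The Weierstrass representation \cite{Fr} says the following. If $D\phi=\frac12U\phi$ on $\Sigma$, with $U$ real-valued, then $\omega_\phi$ restricts to a closed form $dX$ on $\Sigma$. Where $\phi\ne0$, the map $X$ is an immersion with induced metric $|\phi|^4\gamma$ and mean curvature $U|\phi|^{-2}$. Conversely, up to congruence, each conformal immersion of $\Sigma$ in $\R^3$ arises this way. Multiplying $\phi$ by a nonzero quaternion changes $X$ by a similarity.

For a normalized solution $\phi$ of (\ref{eigen}), we put
\[
w=|\phi|,\qquad \epsilon=\|w^2-1\|_{1/2}.
\]
Thus $X$ has metric $w^4\gamma$ and mean curvature $\lambda Hw^{-2}$.

Finally, put $V=e^fH$ and $\varphi=e^{f/2}\phi$. The Dirac operator $D_\sigma$ of $\sigma$ is invertible. By conformal covariance, (\ref{eigen}) becomes
\[
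T_V\varphi=\lambda^{-1}\varphi,\qquad T_V=\tfrac12D_\sigma^{-1}V .
\]
The operator $T_V$ is compact and self-adjoint on $L^2(V\,d\sigma)$, and $\lambda^{-1}$ is its largest eigenvalue. The pairs $(\gamma,\phi)$ and $(\sigma,\varphi)$ give the same map $X$.

\subsection{Properties of the spinorial mass} \label{sub2.2}

The next lemma is a form of the argument in \cite{HM}.

\begin{lemma} \label{harm}
For any smooth spinor $\phi$ on $\Sigma$, there is a spinor $\psi$ on $N$ with
\[
\int_N|\nabla\psi|^2+\frac12\int_\Sigma H|\psi-\phi|^2\le\int_\Sigma\big(\langle B\phi,\phi\rangle+2\langle B\phi,\psi-\phi\rangle\big).
\]
Consequently, $\M\ge0$.
\end{lemma}
\begin{proof}
Extend $\phi$ by zero to $\partial N$, and solve $D^N\psi=0$ with $\pi_+\psi=\pi_+\phi$. Then $\xi=\psi-\phi$ satisfies $\langle D\xi,\xi\rangle=0$ on $\partial N$. The minimal components contribute nothing to (\ref{lich}), and the inequality follows. If $\phi$ solves (\ref{eigen}) then $B\phi=\frac\mu2H\phi$. Completing the square gives $0\le\lambda\mu\int_\Sigma H|\phi|^2$, so $\mu\ge0$.
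\end{proof}

\begin{lemma} \label{bounds}
We have
\begin{equation} \label{twobounds}
\left(\frac{16\pi}{\int V^2\,d\sigma}\right)^{1/2}\le\lambda\le\frac{8\pi}{\int V\,d\sigma}.
\end{equation}
In particular, $\M$, $\epsilon$ and $\|\varphi\|_{W^{1,p}}$ are bounded in terms of $\Lambda$ and $p$.
\end{lemma}
\begin{proof}
The first inequality is B\"ar's eigenvalue bound \cite{Baer} for the metric $V^2\sigma$. For the second one, let $\varphi_0$ be a unit Killing spinor with $D_\sigma\varphi_0=\varphi_0$. Write $V=\overline V+\Delta_\sigma u$ with $\overline V$ constant. Using intrinsic Clifford multiplication, $\sum_ie_i\cdot Y\cdot e_i=0$ in two dimensions, so $D_\sigma(\nabla u\cdot\varphi_0)=-(\Delta_\sigma u)\varphi_0$. Hence
\[
2T_V\varphi_0=\overline V\varphi_0-\nabla u\cdot\varphi_0 .
\]
Then $\langle T_V\varphi_0,\varphi_0\rangle=\overline V/2$ pointwise, so $\lambda^{-1}\ge\overline V/2$. The last statement follows from (\ref{unif}) and elliptic estimates.
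\end{proof}

\begin{remark}
Let $\Sigma$ be the coordinate sphere of radius $r$ in an asymptotically flat manifold with decay rate $\tau>\frac12$. After rescaling, its metric is $O(r^{-\tau})$-close to $\sigma$ in $C^2$, and we can take $V=2+O(r^{-\tau})$. The two bounds in (\ref{twobounds}) then differ by $O(r^{-2\tau})$. As $\int V^2\,d\sigma=\int H^2\,dA$, we obtain $\M=m_H+O(r^{1-2\tau})$. The Hawking mass approaches the ADM mass \cite{FST}, so $\M$ does too.
\end{remark}

\subsection{Conformal deformations of the ball} \label{sub2.3}

\begin{proof}[Proof of Proposition \ref{example}]
Let $u$ be a homogeneous harmonic polynomial of degree $l\ge2$ with $\int u^2\,d\sigma=1$. For small $s$, the metric $(1+su)^4g_{Eucl}$ on the unit ball is scalar-flat and $3$-pinched. It has $e^f=(1+su)^2$ and $V=2+4slu/(1+su)$. Up to $O(s^3)$,
\begin{gather*}
\int V\,d\sigma=8\pi-4ls^2,\qquad \int H\,dA=8\pi+(4l+2)s^2,\\
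\int H^2\,dA=16\pi+16l(l-1)s^2 .
\end{gather*}
Hence for small $s\ne0$ we have $m_H<0$ and, from (\ref{twobounds}), $8\pi\M\le4ls^2+O(s^3)$.

The isometric embedding depends smoothly on $s$. Its second fundamental form $A_0$ has traceless part $O(s)$, so
\[
H_0=2\sqrt K+O(s^2)=2+(2l^2+2l-4)su+O(s^2).
\]
The first variation of $\int H_0\,dA$ is $\frac12\int\langle H_0\gamma-A_0,\dot\gamma\rangle\,dA$ \cite{MST}. Here this equals
\[
2\int H_0\,u(1+su)^3\,d\sigma=4(l^2+l+1)s+O(s^2).
\]
Thus $8\pi m_{BY}=2l(l-1)s^2+O(s^3)$. If $\M$ were zero then by Theorem \ref{factor}, $X$ would be an isometric immersion with mean curvature $H$, giving $m_{BY}=0$. So for small $s\ne0$, Theorem \ref{main} gives $m_B>0$ and $m_{BY}/m_B\ge(l-1)/(4C)$. We now take $l$ large.
\end{proof}

\section{The background surface} \label{sect3}

This section is about the map $X$. Section \ref{sub3.1} has the level set formula. In Section \ref{sub3.2} we show that $X$ is close to a convex surface when the mass is small. Section \ref{sub3.3} has a lemma about cutting along a level set. In Section \ref{sub3.4} we prove Theorem \ref{factor}.

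\subsection{Harmonic functions} \label{sub3.1}

Attach to $\Sigma$ a smooth end that is Euclidean near infinity and is foliated by spheres of positive mean curvature. There is no condition on its scalar curvature. By \cite[Lemma 4.1]{HI}, the resulting manifold has an exterior region, which has minimal boundary and is diffeomorphic to the complement of finitely many balls in $\R^3$. By the maximum principle, this region contains the attached end. Removing the end leaves a compact manifold $N'$, bounded by $\Sigma$ and minimal spheres, whose interior lies in $N$.

Given a smooth function on $\Sigma$, its {\em harmonic extension} $u$ will mean the extension to $N'$ of least Dirichlet energy, among those that are constant on each minimal boundary sphere. It is smooth and harmonic, with zero flux through each of these spheres.

Suppose that $u|_\Sigma$ is a Morse function. Let $b_0(s)$ be the number of components of $\Sigma\cap u^{-1}(s)$. Away from the critical points, define $\eta$ on $\Sigma$ by $\sinh\eta=\partial_\nu u/|\nabla^\Sigma u|$.

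\begin{lemma} \label{stern}
We have
\begin{equation} \label{sternineq}
\frac12\int_{N'}\frac{|\nabla^2u|^2}{|\nabla u|}+\int_\Sigma\big(H|\nabla u|+\eta\,\Delta_\gamma u\big)\,dA\le2\pi\int_\R b_0(s)\,ds .
\end{equation}
The two sides are equal if $N'$ is replaced by a domain in $\R^3$ and $u$ by a linear function whose regular level sets in the domain are unions of disks.
\end{lemma}
\begin{proof}
For a harmonic function, \cite[Proposition 2.1]{AKY} says that
\[
\frac12\int_{N'}\left(\frac{|\nabla^2u|^2}{|\nabla u|}+R|\nabla u|\right)+\int_{\partial N'}\big(H|\nabla u|-\langle\nabla^{\partial}u,\nabla^{\partial}\eta\rangle\big)\le2\pi\int_\R\chi(u^{-1}(s))\,ds,
\]
where the term with $\eta$ is omitted at points where the tangential gradient $\nabla^\partial u$ vanishes. The minimal spheres contribute nothing. On $\Sigma$ we can integrate by parts, since
\begin{equation} \label{etabound}
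|\eta|\le\log\big(2|\nabla u|/|\nabla^\Sigma u|\big).
\end{equation}
A closed component of a regular level set would have nonzero flux. Together with some of the minimal spheres it would bound a region, which is impossible. Hence each component meets $\Sigma$, and $\chi(u^{-1}(s))\le b_0(s)$ for almost all $s$. This proves (\ref{sternineq}).

In the Euclidean case, the boundary curvature $\kappa$ of a level set satisfies $\kappa|\nabla^\Sigma u|=H|\nabla u|-\langle\nabla^\Sigma u,\nabla^\Sigma\eta\rangle$. Equality follows from Gauss-Bonnet and the coarea formula.
\end{proof}

\begin{lemma} \label{extend}
Any $U\in C^\infty(S^2)$ has an extension to $N'$ that is constant on each minimal boundary sphere and whose Dirichlet energy is bounded in terms of $U$ and $\Lambda$.
\end{lemma}
\begin{proof}
We can write $U$ as a compactly supported smooth function of the coordinates $x^1,x^2,x^3$ of $S^2\subset\R^3$. So it is enough to treat the harmonic extension $u$ of $x^a$. The quantities $\sup|\Delta_\gamma x^a|$ and $\int_\Sigma\big|\log|\nabla^\Sigma x^a|\big|$ are bounded. Hence (\ref{sternineq}) and (\ref{etabound}) give
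\[
\int_\Sigma|\nabla u|\le C+C\int_\Sigma\log(1+|\nabla u|).
\]
It follows that $\int_\Sigma|\nabla u|\le C$. Then $\int_{N'}|\nabla u|^2=\int_\Sigma u\,\partial_\nu u\le C$.
\end{proof}

\subsection{Sequences with small mass} \label{sub3.2}

Let $\{N_j\}$ be a sequence with $\mu_j\to0$. After passing to a subsequence, $f_j$ converges in $C^1$, while $K_j$, $H_j$ and $V_j$ converge weak-$*$ in $L^\infty$. We denote limits by the subscript $\infty$.

Whenever $V_j\to V_\infty$ weak-$*$, we have
\begin{equation} \label{norm}
T_{V_j}\to T_{V_\infty}\quad\text{in operator norm on }C^{1/2}.
\end{equation}
To see this, note that a bounded sequence $\{\xi_j\}$ in $C^{1/2}$ is precompact in $C^0$. So $(V_j-V_\infty)\xi_j\to0$ weakly in $L^8$, and $D_\sigma^{-1}:L^8\to C^{1/2}$ is compact. In particular, the largest eigenvalue of $T_{V_\infty}$ is one, and the spectral projections for the eigenvalues near one converge in norm.

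\begin{proposition} \label{limit}
After passing to a further subsequence, the following statements hold. \\
1. The kernel of $T_{V_\infty}-1$ has quaternionic dimension one. \\
2. The functions $w_j$ are bounded in $W^{2,p}$ and converge to $1$ in $C^1$. \\
3. After translations, the maps $X_j$ are bounded in $W^{2,p}$ and converge in $C^1$ to a conformal embedding $X_\infty$. Its image is a convex $C^{1,1}$-surface with principal curvatures in $[\Lambda^{-2},\Lambda]$.
\end{proposition}
\begin{proof}
Let $\varphi$ be any element of the kernel and put $\phi=e^{-f_\infty/2}\varphi\in W^{1,p}$. We claim that $|\phi|$ is constant.

Applying the spectral projections, $\varphi$ is a uniform limit of orthogonal sums of eigenspinors of $T_{V_j}$, with eigenvalues approaching one. This gives smooth spinors $\phi'_j\to\phi$ with $\|B_j\phi'_j\|_{L^2}\to0$. Lemma \ref{harm} gives spinors $\psi_j$ on $N_j$ with $\int_{N_j}|\nabla\psi_j|^2\to0$ and $\psi_j\to\phi$ in $L^2(\Sigma)$.

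Given $\chi\in C_c^\infty(\R)$, put $\beta_j=\chi(|\psi_j|^2)\,\omega_{\psi_j}$. Then $|d\beta_j|\le C|\nabla\psi_j|$. Given $U\in C^\infty(S^2)$, let $U_j$ be its extension from Lemma \ref{extend}. By Stokes' theorem and Cauchy-Schwarz,
\[
\int_\Sigma\beta_j\wedge dU=\int_{N'_j}d\beta_j\wedge dU_j\longrightarrow0 .
\]
Hence $\chi(|\phi|^2)\,\omega_\phi$ is closed on $\Sigma$, for each $\chi$. In particular $\omega_\phi$ and $|\phi|^2\omega_\phi$ are closed, so $d|\phi|^2\wedge\omega_\phi=0$. Where $\phi\ne0$, the components of $\omega_\phi$ span $T^*\Sigma$. Thus $d|\phi|^2=0$ almost everywhere, which proves the claim.

If the kernel had quaternionic dimension greater than one then some nonzero element would vanish at a point. This proves part 1. By Lemma \ref{bounds}, a subsequence of the normalized eigenspinors $\varphi_j$ converges, weakly in $W^{1,p}$ and strongly in $C^{1/2}$, to an element $\varphi_\infty$ of the kernel. So $w_j\to1$ uniformly, and $X_j$ is bounded in $W^{2,p}$ and converges in $C^1$ to an isometric immersion $X_\infty$ of $\gamma_\infty$.

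The shape operator $A_j$ of $X_j$ is bounded in $L^p$. The Gauss equation is
\begin{equation} \label{gauss}
w_j^4\det A_j=K_j-2\Delta_{\gamma_j}\log w_j ,
\end{equation}
from which part 2 follows. Since $\det A_j$ is the Jacobian of the Gauss map, it converges weakly to $\det A_\infty$. Thus $\det A_\infty=K_\infty$, and the trace of $A_\infty$ is $H_\infty$. This gives the bounds on the principal curvatures, almost everywhere. Hence $X_\infty$ is locally the graph of a uniformly convex $C^{1,1}$-function. Its Gauss map is a local homeomorphism of $S^2$, so it is a homeomorphism. As in Hadamard's theorem, $X_\infty$ is then an embedding onto the boundary of a convex body.
\end{proof}

We put the origin in the interior of this convex body. After a reflection, we can assume that $X_\infty$ preserves the boundary orientation.

When we say that we work {\em along the sequence}, we mean along this subsequence with $j$ large. We then drop the index $j$. Bounds and constants may depend on the sequence, but not on $j$. Note that $\epsilon\to0$.

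\subsection{Cutting along a level set} \label{sub3.3}

Let $Z$ be an oriented Riemannian three-manifold-with-boundary and let $F:Z\to\R^3$ be smooth. Let $\dis(F)$ be the pointwise distance, in operator norm, from $dF$ to the set of orientation-preserving linear isometries. It is locally Lipschitz, with $|\nabla\dis(F)|\le|\nabla^2F|$.

\begin{lemma} \label{cut}
There is some $\delta_0>0$ with the following property. Let $\rho\ge\dis(F)$ be a locally Lipschitz function for which $\{\frac14\le\rho\le\frac12\}$ is compact. Put $\A(t)=\area\{\rho=t\}$. Suppose that $0<\delta\le\delta_0$,
\[
\int_{\{\frac14<\rho<\frac12\}}|\nabla\rho|^2\le\delta
\quad\text{and}\quad
\area\big(\partial Z\cap\{t<\rho<\tfrac12\}\big)\le2\A(t)+\delta
\]
for almost all $t\in(\frac14,\frac12)$. Then $\A(t)\le\delta$ on a subset of $(\frac14,\frac12)$ of positive measure.
\end{lemma}
\begin{proof}
Let $U\subset\{\rho\le\frac12\}$ be a precompact set of finite perimeter. Let $\theta(x)$ be the number of points of $U\cap F^{-1}(x)$. For a $2$-form $\beta$ on $\R^3$, the area formula and Stokes' theorem give
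\begin{equation} \label{mult}
\int_{\R^3}\theta\,d\beta=\int_{\partial U}F^*\beta .
\end{equation}
So $\theta$ has total variation at most $C\area(\partial U)$. As $\theta$ is integer-valued, the Sobolev inequality gives
\begin{equation} \label{isop}
\vol(U)\le8\int\theta\le8\int\theta^{3/2}\le C\area(\partial U)^{3/2}.
\end{equation}

Suppose that $\A>\delta$ almost everywhere on $(\frac14,\frac12)$. For $0<r<\frac18$, put $U_r=\{|\rho-\frac38|<r\}$, $v(r)=\vol(U_r)$ and $e(r)=\int_{U_r}|\nabla\rho|^2$. For almost all $r$, the hypothesis on $\partial Z$, equation (\ref{isop}) and the coarea formula give
\[
v^{2/3}\le C\big(\A(\tfrac38-r)+\A(\tfrac38+r)\big)\le C\sqrt{v'e'} .
\]
That is, $1\le C\sqrt{(-v^{-1/3})'\,e'}$. Integrating over $(\frac1{16},\frac18)$ and using Cauchy-Schwarz, we obtain $v(\frac1{16})\le C\delta^3$. Then
\[
\frac\delta8\le\int_{U_{1/16}}|\nabla\rho|\le\sqrt{\delta\,v(\tfrac1{16})}\le C\delta^2 .
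\]
The constants are universal, so this is a contradiction if $\delta_0$ is small.
\end{proof}

\subsection{The conformal factor} \label{sub3.4}

We work along the sequence. By Proposition \ref{limit}, $X$ embeds $\Sigma$ as the boundary of a closed star-shaped domain $\Omega$. The map $\Xi:\R^3\to\R^3$ given by $\Xi(rx)=rX(x)$, for $r\ge0$ and $x\in S^2$, preserves orientation and is uniformly bi-Lipschitz.

Let $F:N'\to\R^3$ be the harmonic extension of $X$. Put $\rho=\dis(F)$. On the minimal boundary spheres $dF$ is degenerate, so $\rho\ge1$ there.

\begin{lemma} \label{hess}
We have
\[
\int_{\{\rho\le\frac12\}}|\nabla^2F|^2+\area\big(\Sigma\cap\{\rho\ge\tfrac18\}\big)\le C_1\mu
\]
for some constant $C_1$.
\end{lemma}
\begin{proof}
We first show that a plane $P$ transverse to $\partial\Omega$ meets $\Omega$ in a union of disks. If not then $P-\Omega$ has a bounded component $W$. Let $r>1$ be the smallest number with $\overline W\subset r\Omega$. Then $W$ touches $\partial(r\Omega)$ from inside, at an interior point of $W$. This contradicts the positivity of the mean curvature of $\partial(r\Omega)$.

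Choose orthonormal coordinates so that each $X^a$ is a Morse function. Let $\nu_X$ be the outward normal of $\Omega$. Put $u=F^a$, $n=\partial_\nu u$ and $n_0=w^2\nu_X^a$. Then
\[
|\nabla^\Sigma u|^2+n_0^2=w^4,\qquad \Delta_\gamma u=-\lambda Hn_0 .
\]
Define $\eta_0$ by $\sinh\eta_0=n_0/|\nabla^\Sigma u|$. We apply the equality case of Lemma \ref{stern} to the function $x^a$ on $\Omega$. Written in terms of $\gamma$, it says
\[
\int_\Sigma\big(\lambda Hw^2+\eta_0\,\Delta_\gamma u\big)\,dA=2\pi\int_\R b_0(s)\,ds .
\]
Subtracting this from (\ref{sternineq}) gives
\begin{equation} \label{deficit}
\frac12\int_{N'}\frac{|\nabla^2u|^2}{|\nabla u|}+\lambda\int_\Sigma H\Gamma\le\mu\int_\Sigma H|\nabla u| ,
\end{equation}
where
\[
\Gamma=|\nabla u|-w^2-n_0(\eta-\eta_0)=\int_{n_0}^n\frac{(s-n_0)\,ds}{\sqrt{|\nabla^\Sigma u|^2+s^2}}\ge\frac{(n-n_0)^2}{2(w^2+|n-n_0|)} .
\]
On $\Sigma$ we have $|\nabla u|\le w^2+|n-n_0|\le C(1+\Gamma)$. As $\mu\to0$, it follows that the left-hand side of (\ref{deficit}) is at most $C\mu$.

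Where $\rho\le\frac12$ we have $|\nabla u|\le2$, which gives the bound on $\nabla^2F$. On $\Sigma$ we have $\rho\le|w^2-1|+|\partial_\nu F-w^2\nu_X|$. Since $w\to1$, the bound on $\int\Gamma$ gives the bound on the area.
\end{proof}

\begin{proposition} \label{trace}
Along the sequence, $\epsilon^2\le C\mu$.
\end{proposition}
\begin{proof}
Take any $\delta$ with $C_1\mu<\delta\le\delta_0$. By Lemmas \ref{cut} and \ref{hess}, there is some $t\in(\frac14,\frac12)$ so that $U=\{\rho<t\}$ has finite perimeter and $\area\{\rho=t\}\le\delta$.

Put $G=\Xi^{-1}\circ F$. It is the identity on $\Sigma=S^2$. On $U$, its derivative is bounded and its Jacobian has a positive lower bound. Let $\theta$ be the multiplicity function of $G|_U$ and let $1_{B^3}$ be the characteristic function of the unit ball. The boundary of $U$ differs from $\Sigma$ by an area of at most $2\delta$. As in (\ref{mult}), the total variation of $\theta-1_{B^3}$ is at most $C\delta$. Hence
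\begin{equation} \label{theta}
\|\theta-1_{B^3}\|_{L^{3/2}}\le C\delta .
\end{equation}

Put $a=w^2-1$ and $\zeta=\sqrt{-\Delta_\sigma}\,a$. Since $\int a\,dA=0$, we have $\epsilon^2\le C\int a\zeta\,d\sigma$. Let $\alpha_0$ be the coexact $1$-form on $S^2$ with $d\alpha_0=\zeta\,d\sigma$. It satisfies $\|\alpha_0\|_s\le C\|a\|_s$. A standard right inverse to the trace map extends $\alpha_0$ to a smooth compactly supported $1$-form $\alpha$ on $\R^3$, with
\[
\|d\alpha\|_{L^2}\le C\|a\|_{1/2}=C\epsilon,\qquad
\|d\alpha\|_{L^6}\le C\|\alpha\|_{W^{2,2}}\le C\|a\|_{3/2}\le C .
\]
From (\ref{theta}) and H\"older's inequality,
\begin{equation} \label{pull}
\int_U|G^*d\alpha|^2\le C\int_{\R^3}\theta\,|d\alpha|^2\le C(\epsilon^2+\delta).
\end{equation}

Let $s_2$ be the middle singular value of $dF$. It is Lipschitz, with $|\nabla s_2|\le|\nabla^2F|$. On the two-plane $T\Sigma$, the map $dF$ multiplies lengths by $w^2$. The min-max formula for $s_2$ gives $s_2\le w^2$ and the max-min formula gives $s_2\ge w^2$. Thus $s_2-1=a$ on $\Sigma$.

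Let $\chi$ be a fixed cutoff function of $\rho$ that equals one when $\rho\le\frac18$ and vanishes when $\rho\ge\frac14$. By Stokes' theorem, Lemma \ref{hess} and (\ref{pull}),
\[
\int_\Sigma\chi a\zeta\,d\sigma=\int_Ud\big(\chi\,(s_2-1)\big)\wedge G^*d\alpha\le C\sqrt{\delta}\,\sqrt{\epsilon^2+\delta}.
\]
As $W^{1/2,2}\subset L^4$ and $a$ is bounded in $W^{2,2}$, we also have
\[
\int_\Sigma(1-\chi)a\zeta\,d\sigma\le C\sqrt\delta\,\|a\|_{L^4}\|\zeta\|_{L^4}\le C\sqrt\delta\,\epsilon .
\]
Adding the two inequalities gives $\epsilon^2\le C\sqrt\delta\,\epsilon+C\delta$, so $\epsilon^2\le C\delta$. We now let $\delta$ decrease to $C_1\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{factor}]
If the theorem fails then there is a sequence with $\epsilon_j^2>j\mu_j$. By Lemma \ref{bounds}, $\mu_j\to0$. This contradicts Proposition \ref{trace}.
\end{proof}

\section{Extensions} \label{sect4}

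In this section we prove Theorem \ref{main}. Section \ref{sub4.1} constructs a flat collar from the background surface to a convex surface. Section \ref{sub4.2} corrects its boundary metric. Section \ref{sub4.3} makes the collar scalar-flat, and Section \ref{sub4.4} completes it to an extension. In these constructions we work along the sequence of Section \ref{sub3.2}. Finally, Section \ref{sub4.5} has the lower bound.

A function on $S^2\times[0,1]$ will be called bounded in $L^p$, or in $W^{k,p}$, if its restrictions to the spheres $S^2\times\{t\}$ are bounded independently of $j$ and $t$. Fix a smooth function $\chi:[0,1]\to[0,1]$ that equals one near zero and vanishes on $[\frac12,1]$.

\subsection{A flat collar} \label{sub4.1}

Although $X$ is $C^1$-close to a convex surface, it need not be convex. We deform it to one that is, keeping the mean curvature pinched.

\begin{lemma} \label{path}
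There is a smooth family $\{Y_t\}_{t\in[0,1]}$ of conformal immersions of $S^2$, with $Y_0=X$, having the following properties. \\
1. For $t\ge\frac12$, $Y_t$ is a fixed smooth convex surface with positive curvature. \\
2. $Y_t$, $\partial_tY_t$ and $\partial_t^2Y_t$ are bounded in $W^{2,p}$. As $j\to\infty$, we have $Y_t\to X_\infty$ and $\partial_tY_t\to0$ in $C^1$, uniformly in $t$. \\
3. The mean curvature of $Y_t$ lies between positive constants, and its $t$-derivative is bounded.
\end{lemma}
\begin{proof}
Average the support function of $X_\infty(S^2)$ over rotations near the identity. This gives smooth convex surfaces that converge to $X_\infty(S^2)$ and have principal curvatures in $[\Lambda^{-2},\Lambda]$. Choose conformal parametrizations $X_j^*$ whose conformal factors $f_j^*$ are bounded as in (\ref{unif}). Put $V_j^*=e^{f_j^*}H_j^*$. The equation
\[
\Delta_\sigma X_j^*=-e^{f_j^*}V_j^*\nu_j^*
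\]
shows that $X_j^*$ is bounded in $W^{2,p}$. A subsequence converges in $C^1$ to a conformal parametrization of $X_\infty(S^2)$. After relabelling, and composing with a fixed conformal diffeomorphism of $S^2$, we can assume that $X_j^*\to X_\infty$. The same equation then shows that $V_j^*\to V_\infty$ weak-$*$. By the Weierstrass representation, one is an eigenvalue of $T_{V_j^*}$.

Dropping $j$, put $V_t=\chi(t)V+(1-\chi(t))V^*$. By (\ref{norm}), $T_{V_t}$ approaches $T_{V_\infty}$ in norm, and its $t$-derivatives approach zero. By part 1 of Proposition \ref{limit}, it has a single eigenvalue $\lambda_t^{-1}$ near one, with a quaternionic line as eigenspace. Let $\Pi_t$ be the spectral projection, written as an integral of the resolvent over a fixed circle. Put $\varphi_t=\Pi_t\varphi$.

Then $\lambda_t\to1$ and $\varphi_t\to\varphi_\infty$ in $C^{1/2}$, and their $t$-derivatives approach zero. Differentiating $\varphi_t=\lambda_tT_{V_t}\varphi_t$ shows that $\varphi_t$ and its first two $t$-derivatives are bounded in $W^{1,p}$. Let $Y_t$ be the immersion defined by $\varphi_t$ that agrees with $X$ at a fixed basepoint. Its mean curvature is $\lambda_tV_t|\varphi_t|^{-2}$. For $t\ge\frac12$ it differs from $X^*$ by a similarity. The lemma follows.
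\end{proof}

The map $(x,t)\mapsto e^tY_t(x)$ is $C^1$-close to $(x,t)\mapsto e^tX_\infty(x)$. It therefore induces a flat metric $\widehat g$ on $S^2\times[0,1]$ that is uniformly equivalent to $\sigma+dt^2$. Both $\widehat g$ and $\partial_t\widehat g$ are bounded in $W^{1,p}$.

We call the spheres $S^2\times\{t\}$ the leaves. With respect to $\widehat g$, let them have unit normal $\widehat\nu$, shape operator $\widehat A$, mean curvature $\widehat H$ and area form $\widehat J\,d\sigma$. Write
\[
\partial_t=\widehat\ell\,\widehat\nu+b ,
\]
where the lapse $\widehat\ell$ is positive and the shift $b$ is tangent to the leaves. Both are bounded in $W^{1,p}$.

\subsection{Conformal correction} \label{sub4.2}

\begin{lemma} \label{v}
There is a smooth function $v$ on $S^2\times[0,1]$ with the following properties. \\
1. At $t=0$, $v=w^{-1}$ and $\widehat\nu v=0$. For $t\ge\frac12$, $v=1$. \\
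2. As $j\to\infty$, $v\to1$ in $C^1(S^2\times[0,1])$. All second derivatives of $v$ are bounded in $L^p$. \\
3. We have
\[
\int_0^1\big(\|v-1\|_1^2+\|\partial_tv\|_0^2+\|\partial_t^2v\|_{-1}^2\big)\,dt\le C\epsilon^2 .
\]
\end{lemma}
\begin{proof}
Put $v_0=w^{-1}-1$ and $v_1=dv_0(b|_{t=0})$. Then $v_0$ is bounded in $W^{2,p}$, $v_1$ is bounded in $W^{1,p}$, and $\|v_0\|_{1/2}+\|v_1\|_{-1/2}\le C\epsilon$. Put
\[
v=1+\chi(t)\,e^{t^2\Delta_\sigma}(v_0+tv_1).
\]
Part 1 is immediate. Part 3 follows by expanding in spherical harmonics and integrating in $t$. The $L^p$-smoothing estimates for the heat semigroup bound the second derivatives of $v$ by $\|v_0\|_{W^{2,p}}+\|v_1\|_{W^{1,p}}$. They also bound $v-1$ and its first derivatives in $L^p$ by $\|v_0\|_{W^{1,p}}+\|v_1\|_{L^p}$, which approaches zero. Interpolating on each leaf gives part 2.
\end{proof}

Put $\overline g=v^4\widehat g$. Its lapse is $\ell=v^2\widehat\ell$ and its shift is $b$. Its leaves are conformal to $\sigma$, with area form $J\,d\sigma$, where $J=v^4\widehat J$. Putting $\kappa=\widehat\nu(\log v)$, their shape operator and mean curvature are
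\[
\overline A=v^{-2}(\widehat A+2\kappa),\qquad \overline H=v^{-2}(\widehat H+4\kappa).
\]
The leaf at $t=0$ has metric $\gamma$ and mean curvature $\lambda H$.

Let $\overline K$ be the Gauss curvature of the leaves and let $\overline R$ be the scalar curvature of $\overline g$. Put
\[
h=\overline HJ,\qquad q=(\det\overline A)J,\qquad P=(\det\overline A-\overline K)J,\qquad Q=-\tfrac12\ell\,\overline RJ .
\]

\begin{lemma} \label{coeff}
The functions $h$ and $\ell$ lie between positive constants, and $\partial_t\ell$ is bounded. The functions $\partial_th$, $q$, $P$ and $Q$ are bounded in $L^p$. Furthermore,
\[
\int_0^1\big(\|P\|_{-1}^2+\|Q\|_{-1}^2\big)\,dt\le C\epsilon^2,\qquad \int_0^1\!\!\int Q\,d\sigma\,dt\le0 .
\]
\end{lemma}
\begin{proof}
The statements about $h$, $\ell$ and $q$ follow from Lemmas \ref{path} and \ref{v}. As $\widehat g$ is flat, $\overline KJ=(\det\widehat A)\widehat J-2\Delta_\sigma\log v$. Hence
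\[
P=2\Delta_\sigma\log v+(2\kappa\widehat H+4\kappa^2)\widehat J ,
\]
which gives the statements about $P$.

Next, $\overline R=-8v^{-5}\Delta_{\widehat g}v$, so $Q=4v\,\widehat\ell\,\widehat J\,\Delta_{\widehat g}v$. This is a combination of second derivatives of $v$ with coefficients bounded in $W^{1,p}$, and first derivatives of $v$ with coefficients bounded in $L^p$. So it is bounded in $L^p$. Coefficients of the first kind are multipliers on $W^{-1,2}$, and those of the second kind send $L^2$ to $W^{-1,2}$. Thus
\[
\|Q\|_{-1}\le C\big(\|v-1\|_1+\|\partial_tv\|_0+\|\partial_t^2v\|_{-1}\big).
\]
Finally, $\widehat\nu v$ vanishes at $t=0$ and $t=1$, so the integral of $Q$ is $-4\int|dv|^2_{\widehat g}\,d\!\vol_{\widehat g}$.
\end{proof}

\subsection{The scalar-flat collar} \label{sub4.3}

Let $g$ be the metric with the same leaf metrics and shift as $\overline g$, but with lapse $z=\ell+y$. The function $y$ is to be determined. The leaves have shape operator $A=\frac\ell z\overline A$ and mean curvature $H_g=\frac\ell z\overline H$. The second variation formula and the Gauss equation give
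\begin{equation} \label{second}
(\partial_t-{\mathcal L}_b)(H_gJ\,d\sigma)=\Big(-\Delta_\sigma z+z\big(\overline K+\det A-\tfrac12R_g\big)J\Big)\,d\sigma .
\end{equation}
Put
\[
\Theta=(\overline H-H_g)J=\frac{hy}{\ell+y}.
\]
Subtract (\ref{second}) from the same identity for $\overline g$. We find that $g$ is scalar-flat, with mean curvature $H$ at $t=0$, if and only if
\begin{equation} \label{pde}
\partial_t\Theta=\dv_\sigma(\nabla y+\Theta b)+Py-\frac{q\,y^2}{\ell+y}+Q,\qquad y|_{t=0}=\mu\ell .
\end{equation}

\begin{proposition} \label{solve}
For large $j$, equation (\ref{pde}) has a smooth solution on $S^2\times[0,1]$ with $|y|\le\ell/2$. It satisfies
\[
\int_{S^2\times\{1\}}\Theta\,d\sigma\le8\pi\M+C(\epsilon^2+\mu^2).
\]
\end{proposition}
\begin{proof}
Fix $y_0>0$, independent of $j$, with $\ell\ge2y_0$. As long as $|y|\le y_0$, the equation has the uniformly parabolic form
\[
\partial_ty=\frac{(\ell+y)^2}{h\ell}\Delta_\sigma y+dy(b)+\Psi(x,t,y),
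\]
with $\Psi$ smooth. There is a short-time solution. By the Krylov-Safonov and Schauder estimates, applied with $j$ fixed, it continues as long as $|y|\le y_0$. Suppose that this bound holds on $[0,T]$, where $T\le1$. We will improve it, with constants independent of $T$.

Given $k\ge0$, put $\beta_k(s)=\sign(s)\max(|s|-k,0)$, $\beta=\beta_k(y)$ and
\[
I=\int_0^y\beta_k(s)\,\frac{h\ell}{(\ell+s)^2}\,ds .
\]
Then $I$ is comparable to $\beta^2$, and
\[
|\beta\,\partial_t\Theta-\partial_tI|\le C(1+|\partial_th|)\,|y|\,|\beta| .
\]
Multiply (\ref{pde}) by $\beta$ and integrate over $S^2$. Using $|\Theta b|\le C|y|$, we obtain
\begin{equation} \label{energy}
\frac d{dt}\int I+\frac12\int|\nabla\beta|^2\le C\int_{\{|y|>k\}}Wy^2+\int Q\beta ,
\end{equation}
where $W=1+|\partial_th|+|P|+|q|$ is bounded in $L^4$.

First take $k=0$, so $\beta=y$. By the Sobolev and interpolation inequalities, the right-hand side of (\ref{energy}) is at most $\frac14\int|\nabla y|^2+C\|y\|_0^2+C\|Q\|_{-1}^2$. Gronwall's inequality and Lemma \ref{coeff} give
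\begin{equation} \label{H1}
\int_0^T\|y\|_1^2\,dt\le C(\epsilon^2+\mu^2).
\end{equation}

Next take $k\ge y_0/4$. For large $j$, $\beta$ vanishes at $t=0$. Let $\omega(k)$ be the measure of $\{|y|>k\}\subset S^2\times[0,T]$. Since $|y|\le y_0$, equation (\ref{energy}) and H\"older's inequality give
\[
\sup_t\int\beta^2+\int_0^T\!\!\int|\nabla\beta|^2\le C\omega(k)^{3/4}.
\]
On $S^2$ we have $\int\beta^4\le C\|\beta\|_0^2\|\beta\|_1^2$. Hence for $k'>k$,
\[
(k'-k)^4\,\omega(k')\le C\omega(k)^{3/2}.
\]
De Giorgi iteration now shows that $|y|\le y_0/4+C\omega(y_0/4)^{1/8}$. From (\ref{H1}), $\omega(y_0/4)\to0$ as $j\to\infty$. So $|y|\le y_0/2$ for large $j$, and the solution exists on $[0,1]$.

At $t=0$ we have $\int\Theta\,d\sigma=\mu\int_\Sigma H\,dA=8\pi\M$. Integrating (\ref{pde}), and using the sign of the integral of $Q$, gives
\[
\int_{S^2\times\{1\}}\Theta\,d\sigma\le8\pi\M+C\int_0^1\big(\|P\|_{-1}\|y\|_1+\|y\|_1^2\big)\,dt .
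\]
The proposition follows from (\ref{H1}) and Lemma \ref{coeff}.
\end{proof}

\subsection{The upper bound} \label{sub4.4}

We recall the construction of Shi and Tam \cite[Theorem 2.1 and Lemma 4.2]{ST}. Foliate the exterior of a smooth positively curved surface in $\R^3$ by parallel surfaces. Any positive initial lapse extends uniquely to a lapse for which the metric is scalar-flat. The metric is asymptotically flat, and its mass is at most the Brown-York mass of its boundary.

\begin{proposition} \label{upper}
Along the sequence, $N$ has a scalar-flat extension $E$, foliated by spheres of positive mean curvature, with
\[
m(E)\le\M+C(\epsilon^2+\mu^2).
\]
\end{proposition}
\begin{proof}
Let $\Omega_1$ be the convex body bounded by $Y_1$. For $t\in[\frac12,1]$, the metric $\overline g$ is Euclidean and the leaves are $\partial(e^t\Omega_1)$. We continue this smooth foliation to all $t\ge1$ by the surfaces $\partial(r_1(t)\Omega_1+r_2(t)B^3)$. Here $r_1$ and $r_2$ are nondecreasing, $r_1'+r_2'>0$, $(r_1,r_2)=(e^t,0)$ near $t=1$, and $(r_1',r_2')=(0,1)$ for $t\ge2$. The new leaves have positive curvature, and for $t\ge2$ they are parallel surfaces.

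We continue to solve $R_g=0$ for the lapse $z=\ell+y$. Parametrizing by the normal flow, the equation has the form
\[
\partial_tz=\frac{z^2}{\ell\,\overline H}\big(\Delta z-\overline Kz\big)+c_0z ,
\]
where $\Delta$ is the Laplacian of the leaf and $c_0$ is a smooth function that does not involve $z$. As $\overline K>0$, the maximum principle keeps $z$ between positive constants on bounded time intervals. So the solution continues smoothly, and for $t\ge2$ it is the Shi-Tam solution.

For $t\ge1$ we have $P=Q=0$ and $q>0$, so the integral of $\overline H-H_g$ over a leaf is nonincreasing. At $t=2$, this integral is $8\pi$ times the Brown-York mass. Proposition \ref{solve} now gives the bound on $m(E)$. Finally, the unit normal field of the foliation has positive divergence, so $\partial E$ is outer-minimizing.
\end{proof}

\begin{proof}[Proof of part 1 of Theorem \ref{main}]
Suppose that it fails. Then there is a sequence $\{N_j\}$ for which each extension of the stated kind has mass greater than $j\M_j$. The Shi-Tam construction gives one such extension, with mass at most $\frac1{8\pi}\int H_0\,dA$. This is bounded, because the embedded surface is convex and has diameter at most $\pi\sqrt\Lambda$. So $\mu_j\to0$. Along a subsequence, Propositions \ref{trace} and \ref{upper} give extensions with mass at most $C\M_j$, which is a contradiction.
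\end{proof}

\subsection{The lower bound} \label{sub4.5}

We now let $N$ be any $\Lambda$-pinched manifold and let $E$ be any extension, with mass $m$.

\begin{lemma} \label{witten}
There is a smooth spinor $\psi$ on $E$, with $|\psi|\to1$ at infinity, so that
\[
\int_E|\nabla\psi|^2+\frac\mu2\int_\Sigma H|\psi|^2\le4\pi m .
\]
\end{lemma}
\begin{proof}
Choose a spin structure on $E$, and define $D$ on $\partial E$ using the normal that points toward the end. Let $L$ be the closure in $W^{1/2,2}$ of the span of the solutions to $D\phi=\frac{\lambda'}2H\phi$ with $\lambda'>0$. Since each such $\lambda'$ is at least $\lambda$,
\begin{equation} \label{pos}
\int_\Sigma\langle B\xi,\xi\rangle\ge\frac\mu2\int_\Sigma H|\xi|^2\qquad\text{for }\xi\in L .
\end{equation}
Complete the compactly supported spinors on $E$ in the norm $\|\nabla\xi\|_{L^2}$. Let ${\mathcal H}$ be the subspace with boundary values in $L$. The Lichnerowicz formula and (\ref{pos}) give $\|D^E\xi\|_{L^2}\ge\|\nabla\xi\|_{L^2}$ for $\xi\in{\mathcal H}$.

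We claim that $D^E:{\mathcal H}\to L^2$ has index zero. Extend $H$ to a positive function on $E$ that equals one outside of a compact set. Put $\widetilde g=H^2g_E$. Multiplication by $H^{-1/2}$ sends $L$ to the positive spectral subspace of the boundary Dirac operator of $\widetilde g$. This is the Atiyah-Patodi-Singer boundary condition. It is self-adjoint, as a two-sphere has no harmonic spinors. With this condition $\widetilde D^E$ is Fredholm, and its kernel and cokernel are both given by the decaying harmonic spinors that satisfy the condition; see \cite{BC,Her}. Now
\[
H^{3/2}\widetilde D^EH^{-1/2}=H^{-1/2}D^EH^{1/2}
\]
differs from $D^E$ by a compactly supported operator of order zero. This proves the claim.

Hence $D^E:{\mathcal H}\to L^2$ is an isomorphism. It follows that there is a harmonic spinor $\psi$ that is asymptotic to a constant unit spinor and has $\psi|_\Sigma\in L$. Witten's formula is
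\[
4\pi m=\int_E\left(|\nabla\psi|^2+\frac R4|\psi|^2\right)+\int_\Sigma\langle B\psi,\psi\rangle .
\]
The lemma follows from (\ref{pos}).
\end{proof}

\begin{proof}[Proof of part 2 of Theorem \ref{main}]
By Lemma \ref{bounds}, $\M$ is bounded, so we can assume that $m$ is small. By Lemma \ref{witten}, it is enough to show that $|\psi|\ge\frac12$ on a subset of $\Sigma$ with at least half of its area.

Glue $N$ to $E$. If there are minimal boundary components, we double along them. The mean curvatures match along the gluing surfaces. By \cite{Miao}, the metric is a uniform limit of smooth asymptotically flat metrics with nonnegative scalar curvature, whose masses in the end of $E$ approach $m$. We use one of these metrics that is close to the limit, with mass $m'$.

Let $M_{ext}$ be its exterior region. Let $F:M_{ext}\to\R^3$ be harmonic, with Neumann boundary conditions, and asymptotic to oriented asymptotically flat coordinates. By \cite[Theorem 1.2]{BKKS}, each component satisfies
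\[
\int_{M_{ext}}\frac{|\nabla^2F^a|^2}{|\nabla F^a|}\le16\pi m' .
\]
Let $Z$ be the intersection of $E$ with the interior of $M_{ext}$. On $Z$, put
\[
\rho=\dis(F)+\big||\psi|-1\big| .
\]
Then $\rho\to0$ at infinity, and $\rho>\frac34$ near $\partial M_{ext}$. Also, $\int_{\{\rho<\frac12\}}|\nabla\rho|^2\le C(m+m')$.

For $t\in(\frac14,\frac12)$, the set $U_t=E-\{\rho\le t\}$ is bounded, and the part of its boundary away from $\Sigma$ lies in $\{\rho=t\}$. As $\Sigma$ is outer-minimizing in the original metric,
\[
\area(\Sigma\cap U_t)\le2\area\{\rho=t\}
\]
for almost all $t$. Fix $\delta\le\delta_0$ that is small compared with the lower bound $4\pi/\Lambda$ for $\area(\Sigma)$. If $m$ is small enough then Lemma \ref{cut} applies, and gives some $t$ with $\area(\Sigma\cap U_t)\le2\delta$. On $\Sigma-U_t$ we have $|\psi|\ge\frac12$. This proves the theorem.
\end{proof}

\begin{remark}
The proof of part 2 only needs the mean curvature of $\partial E$ to be at most $H$. The extension in part 1 has a strictly outer-minimizing boundary and contains no closed minimal surface. Thus Theorem \ref{main} remains true if the definition of an extension is changed in any of these three ways.
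\end{remark}

\end{document}
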